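\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\ind}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title[Slowest growth of Fourier sums]{The slowest possible growth of Fourier sums for uniformly bounded orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bochkarev proved that every uniformly bounded orthonormal system admits an integrable function whose Fourier series diverges on a set of positive measure. We determine how mild this divergence can be. For every such system, the maximal operator of the first $N$ partial sums has weak type $(1,1)$ constant at least $c\log\log N$. We construct a complete system of $\pm1$-valued functions for which this constant is at most $C\log\log N$. For the same system we solve Hardy's problem: the partial sums of an integrable function are $o(\log\log n\cdot\log\log\log\log n)$ almost everywhere, and this is best possible. Every regular rate between this one and $\log n$ also occurs.
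\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Hardy, \cite{Ha}, states that the partial sums of the trigonometric Fourier series of an integrable function are $o(\log n)$ almost everywhere. Kolmogorov's example, \cite{Kol}, shows that they can be unbounded almost everywhere. The true order of growth is not known; see \cite{Ma} for a recent account. Chen, \cite{Ch}, showed that no bound of the form $o(\log\log n)$ serves for all functions. Konyagin, \cite{Kon}, replaced $\log\log n$ by $(\log n/\log\log n)^{1/2}$, and Bochkarev, \cite{B2}, obtained $(\log n)^{1/2}$ for the Walsh system. For recent work on the trigonometric case see Gabdullin, \cite{Ga}.

Divergence itself needs no group structure. Answering a question of Alexits, \cite{Al}, and Olevskii, \cite{Ol}, Bochkarev proved in \cite{B1} that for \emph{every} uniformly bounded orthonormal system some integrable function has a Fourier series that diverges on a set of positive measure. By a result of Kazarian, \cite{Ka}, one cannot ask for full measure in this generality.

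This paper concerns the quantitative form of Bochkarev's theorem. How fast must the partial sums grow if we know only that the system is uniformly bounded? Olevskii, \cite{Ol}, showed that the logarithmic growth of the Lebesgue constants is forced by uniform boundedness alone. One might therefore expect a power of $\log n$, as in \cite{Kon,B2}, to be forced as well. We show that it is not, and that the correct order is $\log\log n$.

We first fix some terminology. For a real orthonormal system $\{\phi_n\}_{n\ge0}$ on $[0,1)$ write
\[
S_nf=\sum_{i<n}\avg{f,\phi_i}\phi_i,\qquad S_N^*f=\max_{n\le N}|S_nf|.
\]
Let $L_1(t)=\log(e+t)$ and $L_{k+1}=L_1\circ L_k$. We call a positive sequence $\psi$ the \emph{exact rate} of the system if the following two statements hold.
\begin{itemize}
\item For every $f\in L^1$ we have $S_nf=o(\psi(n))$ almost everywhere.
\item For every positive sequence $\gamma=o(\psi)$ there is $f\in L^1$ such that $\limsup_n|S_nf|/\gamma(n)=\infty$ on a set of positive measure.
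\end{itemize}
Our main result is the following.

\begin{theorem}\label{t.main}
There is a complete orthonormal system on $[0,1)$, whose members take only the values $\pm1$, with the following properties.

\noindent(i) For all $N\ge1$, $\lambda>0$ and $f\in L^1$,
\[
|\{S_N^*f>\lambda\}|\lesssim L_2(N)\,\lambda^{-1}\|f\|_1 .
\]

\noindent(ii) The exact rate of the system is $\Lambda(n)=L_2(n)L_4(n)$.
\end{theorem}

The estimate in (i) cannot be improved for any uniformly bounded system.

\begin{theorem}\label{t.lower}
Let $\{\phi_n\}$ be a real orthonormal system on $[0,1)$ with $|\phi_n|\le B$. There is $c=c(B)>0$ such that for all large $N$ some $g$ with $\|g\|_1\le1$ satisfies
\[
|\{S_N^*g\ge c\,L_2(N)\}|\ge c .
\]
Consequently, for every positive $\gamma=o(L_2)$ there is $f\in L^1$ such that $\limsup_n|S_nf|/\gamma(n)=\infty$ on a set of measure at least $c$.
\end{theorem}

Thus the least possible order of the weak type constant of $S_N^*$ is exactly $\log\log N$. The least possible rate of almost everywhere growth is determined up to the factor $L_4(n)$. We show that this factor is necessary for all systems of the kind we construct, but we do not know whether it is necessary for every bounded system. Theorem \ref{t.lower} is Bochkarev's theorem with the rate made explicit, and our proof follows \cite{B1} in testing against Dirac masses at random points. The main new contribution is the matching construction in Theorem \ref{t.main}.

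We also obtain a convergence test. Let
\[
\omega_1(f,\delta)=\sup_{0<h\le\delta}\int_0^{1-h}|f(x+h)-f(x)|\,dx .
\]
The classical test of Marcinkiewicz for trigonometric series asks that $\int_0^1\omega_1(f,\delta)\,d\delta/\delta<\infty$. Here much less is needed.

\begin{corollary}\label{c.dini}
If $\omega_1(f,\delta)=O(L_2(1/\delta)^{-1-\varepsilon})$ for some $\varepsilon>0$, then the Fourier series of $f$ in the system of Theorem \ref{t.main} converges to $f$ almost everywhere.
\end{corollary}

Our system is obtained by inserting random signs in the recursion that generates the Walsh wave packets. This keeps the combinatorics of the Walsh phase plane, as presented in \cite{Th}, but destroys the multiplicative structure. Other choices of signs give all the larger rates, up to Hardy's.

\begin{theorem}\label{t.all}
Let $\psi$ be nondecreasing, with $\psi(2n)\lesssim\psi(n)$ and $\Lambda\lesssim\psi\lesssim L_1$. Then $\psi$ is the exact rate of some complete orthonormal system of $\pm1$-valued functions.
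\end{theorem}

All these systems have the same tiles, trees and orthogonality relations as the Walsh system. So the geometry of the phase plane cannot by itself decide Hardy's problem for the Walsh system. We make no claim about that problem or its trigonometric version.

The upper bound is organized around a tree lemma and a size lemma, in the manner of \cite{LT}. Summing exponential estimates over a limited number of frequencies is an idea from the study of lacunary partial sums; see \cite{Hu,DL}. Here all frequencies are allowed, and the random signs ensure that only a few of them matter for any given function.

In Section \ref{s.packets} we define the wave packets and expand the partial sums along trees. In Section \ref{s.red} we reduce the upper bounds to Proposition \ref{p.main}, which is proved in Sections \ref{s.tree} to \ref{s.proof}. Section \ref{s.lower} contains the lower bounds, and Section \ref{s.all} the proof of Theorem \ref{t.all}.

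\section{Notation}

All functions are real-valued; complex $f$ are handled by taking real and imaginary parts. The notation $A\lesssim A'$ means that $A\le CA'$, and $A\eqsim A'$ means that $A\lesssim A'\lesssim A$. The constant $C$ is absolute, except that it may depend on $B$, $\psi$ or $f$ when we deal with Theorem \ref{t.lower}, Theorem \ref{t.all} or Corollary \ref{c.dini} respectively.

Let $\D_k$ be the set of dyadic subintervals of $[0,1)$ of length $2^{-k}$. We call $k$ their \emph{generation}. The member of $\D_k$ that contains $x$ is $I_k(x)$, and $I_-,I_+$ are the two halves of $I$. We put
\[
\avg f_I=\frac1{|I|}\int_If,\qquad E_kf(x)=\avg f_{I_k(x)},\qquad Mf=\sup_kE_k|f| .
\]
The symbol $\E$ denotes expectation over auxiliary random variables.

\section{Twisted wave packets, tiles and trees}\label{s.packets}

Fix an integer $r\ge0$. A \emph{tile} of \emph{rank} $r$ and generation $k$, where $0\le k\le r$, is a pair
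\[
P=(I,m),\qquad I\in\D_k,\quad 0\le m<2^{r-k}.
\]
One may picture it as the rectangle $I\times(2^r+2^k[m,m+1))$. Attach a sign $\sigma(P)=\pm1$ to each tile. Tiles of different ranks are regarded as different, although we leave $r$ out of the notation.

The \emph{wave packets} $w_P=w_{I,m}$ are defined by downward induction on the generation. If $k=r$, then $w_{I,0}=\ind_{I_-}-\ind_{I_+}$ is a Haar function. If $k<r$ and $e\in\{0,1\}$, then
\begin{equation}\label{e.rec}
w_{I,2m+e}=\sigma(I_-,m)\,w_{I_-,m}+(-1)^e\sigma(I_+,m)\,w_{I_+,m}.
\end{equation}
We write $\Pi_{I,m}f=\avg{fw_{I,m}}_I\,w_{I,m}$.

\begin{lemma}\label{l.basic}
The following hold for every choice of signs.

\noindent(i) We have $|w_{I,m}|=\ind_I$, and $w_{I,m}$ is constant on the members of $\D_{r+1}$. For fixed $I$, the $w_{I,m}$ form an orthogonal basis for the span of the Haar functions of generation $r$ supported in $I$.

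\noindent(ii) If $I$ has generation less than $r$, then $\Pi_{I,2m}+\Pi_{I,2m+1}=\Pi_{I_-,m}+\Pi_{I_+,m}$.

\noindent(iii) Let $I\in\D_k$ and $J\in\D_{k+d}$ with $J\subsetneq I$ and $k+d\le r$. Put $m'=\lfloor m/2^d\rfloor$. Then
\[
w_{I,m}=\pm\,\sigma(J,m')\,w_{J,m'}\quad\text{on }J .
\]
The constant factor $\pm$ involves only signs of generations less than $k+d$, and $w_{J,m'}$ involves only signs of generations greater than $k+d$.
\end{lemma}

\begin{proof}
The two functions defined by \eqref{e.rec} are orthogonal and have the same span as $w_{I_-,m}$ and $w_{I_+,m}$. This gives (i) by induction, and it gives (ii). Statement (iii) follows by applying \eqref{e.rec} $d$ times.
\end{proof}

Given signs for the tiles of all ranks, we define a \emph{twisted Walsh system} by $\phi_0=1$ and
\[
\phi_{2^r+m}=w_{[0,1),m}\quad(\text{rank }r),\qquad 0\le m<2^r .
\]
By Lemma \ref{l.basic}(i) it is orthonormal and $\pm1$-valued, and $S_{2^r}=E_r$. In particular it is complete.

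For a tile $P=(I,m)$ put $T_Pf=\sum_{l<m}\Pi_{I,l}f$. Then
\begin{equation}\label{e.partial}
S_{2^r+m}f=E_rf+T_{([0,1),m)}f .
\end{equation}
The next lemma writes $T_P$ as a sum over a tree with top $P$. For the Walsh system it is a familiar formula.

\begin{lemma}\label{l.expand}
Let $P=(I,m)$ have generation $k_0$. Put $m_k=\lfloor m/2^{k-k_0}\rfloor$ and $\K=\{k_0\le k<r:\ m_k\text{ is odd}\}$. For $x\in I$ we have
\begin{equation}\label{e.tree}
T_Pf(x)=\sum_{k\in\K}\Pi_{I_k(x),m_k-1}f(x),
\end{equation}
and for each $k\in\K$,
\begin{equation}\label{e.mart}
\Pi_{I_k(x),m_k-1}f(x)=w_P(x)\,(E_{k+1}-E_k)(w_Pf)(x).
\end{equation}
\end{lemma}

\begin{proof}
If $k_0=r$, then $m=0$ and $T_P=0$. Otherwise Lemma \ref{l.basic}(ii) shows that $T_P$ is the sum of $T_{(I_-,\lfloor m/2\rfloor)}$, of $T_{(I_+,\lfloor m/2\rfloor)}$ and, when $m$ is odd, of $\Pi_{I,m-1}$. Iterating gives \eqref{e.tree}.

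By Lemma \ref{l.basic}(iii) we have $\Pi_{I_k(x),m_k}f(x)=w_P(x)E_k(w_Pf)(x)$ for $k_0\le k\le r$. If $m_k$ is odd, Lemma \ref{l.basic}(ii) gives
\[
\Pi_{I_k(x),m_k-1}f(x)=\Pi_{I_{k+1}(x),m_{k+1}}f(x)-\Pi_{I_k(x),m_k}f(x),
\]
and \eqref{e.mart} follows.
\end{proof}

We record a consequence for use in the lower bounds. Let $s\le r$, $0\le q<2^{r-s}$ and $\K\subset\{0,\dots,s-1\}$, and put
\begin{equation}\label{e.nq}
n'(q)=2^r+2^sq,\qquad n(q)=n'(q)+\sum_{k\in\K}2^k .
\end{equation}
The expansions \eqref{e.tree} for these two indices have the same terms in generations $k\ge s$. Hence
\begin{equation}\label{e.diff}
S_{n(q)}f-S_{n'(q)}f=\phi_{n(q)}\sum_{k\in\K}(E_{k+1}-E_k)(\phi_{n(q)}f).
\end{equation}

\section{Reduction of the upper bounds}\label{s.red}

Let $d_r$ be the least integer with $2^{d_r}\ge64(r+2)^3$. The sequence $d_r$ is nondecreasing, and $d_r\eqsim L_2(n)$ for $2^r\le n<2^{r+1}$. All our upper bounds follow from the next statement.

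\begin{proposition}\label{p.main}
There is a twisted Walsh system with the following property. For every $f\in L^1$ there are a set $F$ with $|F|\lesssim\|f\|_1$ and functions $0\le G_1\le G_2\le\cdots$ such that
\begin{equation}\label{e.G}
|\{G_d>3ld\}|\le3^{-l}\|f\|_1,\qquad d,l=1,2,\dots,
\end{equation}
and
\begin{equation}\label{e.main}
|S_nf(x)|\lesssim d_r+G_{d_r}(x)\qquad\text{for }x\notin F,\quad 2^r\le n<2^{r+1},\quad r\ge0 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t.main}]
Let $2^r\le N<2^{r+1}$. We use \eqref{e.main}, the monotonicity of $G_d$, and \eqref{e.G} with $d=d_r$ and $l=1$. These give $S_N^*f\lesssim d_r$ outside a set of measure $\lesssim\|f\|_1$. Statement (i) follows by homogeneity.

Next apply \eqref{e.G} with $d=2^j$ and $l=\lceil2\log(j+2)\rceil$, and sum over $j\ge0$. Outside a set of measure $\lesssim\|f\|_1$ we get $G_{2^j}\lesssim2^j\log(j+2)$ for all $j$. By monotonicity, $G_d\lesssim d\,L_2(d)$ there for all $d$. By \eqref{e.main} and homogeneity,
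\begin{equation}\label{e.weak}
\Big|\Big\{\sup_n\frac{|S_nf|}{\Lambda(n)}>\lambda\Big\}\Big|\lesssim\frac{\|f\|_1}\lambda .
\end{equation}
Since $S_nE_kf=E_kf$ for $n\ge2^k$, the function $\limsup_n|S_nf|/\Lambda(n)$ does not change when $f$ is replaced by $f-E_kf$. Letting $k\to\infty$ in \eqref{e.weak}, we see that it vanishes almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.dini}]
Put $r_j=2^{2^j}$. Then
\[
\|f-E_{r_j}f\|_1\le2\omega_1(f,2^{-r_j})\lesssim2^{-j(1+\varepsilon)} .
\]
For $2^{r_j}\le n\le2^{r_{j+1}}$ we have $S_nf-E_{r_j}f=S_n(f-E_{r_j}f)$. By Theorem \ref{t.main}(i), the set where one of these differences exceeds $2^{-j\varepsilon/2}$ in modulus has measure $\lesssim2^{-j\varepsilon/2}$. Now use the Borel--Cantelli lemma and the almost everywhere convergence of $E_{r_j}f$ to $f$.
\end{proof}

\section{The tree lemma}\label{s.tree}

In this section the signs are arbitrary and $\|f\|_1\le1$. Let $\mathcal J$ be the collection of maximal dyadic intervals $J$ with $\avg{|f|}_J>1$, and let $\Omega$ be their union. Then $|\Omega|\le\|f\|_1$ and $\avg{|f|}_J\le2$ for $J\in\mathcal J$. Also $|f|\le1$ almost everywhere outside $\Omega$.

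Call a dyadic interval \emph{regular} if it is not contained in a member of $\mathcal J$. Regular intervals satisfy $\avg{|f|}_I\le1$. If $x\notin\Omega$, then all the intervals $I_k(x)$ are regular.

\begin{lemma}[Tree lemma]\label{l.tree}
There is an absolute $c>0$ such that for every tile $P=(I,m)$ with $I$ regular and every $t>0$,
\[
|\{x\in I\setminus\Omega:\ |T_Pf(x)|>t\}|\lesssim e^{-ct}|I| .
\]
\end{lemma}

\begin{proof}
Define $g$ on $I$ by $g=w_Pf$ outside $\Omega$ and $g=\avg{w_Pf}_J$ on each $J\in\mathcal J$ contained in $I$. Then $|g|\le2$, and $g$ has the same average as $w_Pf$ on every regular subinterval of $I$. By Lemma \ref{l.expand}, on $I\setminus\Omega$ we have $|T_Pf|=|u|$, where
\[
u=\sum_{k\in\K}(E_{k+1}-E_k)g .
\]
We have $\avg u_I=0$. For every dyadic $I'\subset I$, orthogonality gives
\[
\avg{|u-\avg u_{I'}|^2}_{I'}\le\avg{g^2}_{I'}\le4 .
\]
The claim now follows from the dyadic John--Nirenberg inequality.
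\end{proof}

The members of $\mathcal J$ that are not much shorter than a given regular interval will be estimated without cancellation, by a function of Marcinkiewicz type. For regular $I$ and $d\ge1$ put
\[
\Omega_d(I)=\bigcup\{J\in\mathcal J:\ J\subset I,\ |J|>2^{-d}|I|\},\qquad
\eta_d(I)=\frac1{|I|}\int_{\Omega_d(I)}|f| .
\]
Put $\eta_d(I)=0$ for all other dyadic $I$, and define $G_d=\sum_I\eta_d(I)\ind_I$. These functions increase with $d$.

\begin{lemma}\label{l.G}
The functions $G_d$ satisfy \eqref{e.G}.
\end{lemma}

\begin{proof}
Each $J\in\mathcal J$ is a part of $\Omega_d(I)$ for at most $d$ intervals $I$. Hence, for every regular $I'$,
\begin{equation}\label{e.pack}
\sum_{I\subset I'}\eta_d(I)|I|\le d\int_{I'}|f|\le d|I'| .
\end{equation}
Let $O_l=\{G_d>3ld\}$. Taking $I'=[0,1)$ gives $|O_1|\le\|f\|_1/3$.

The set $O_l$ is the disjoint union of the maximal intervals $I'$ with $\sum_{I\supset I'}\eta_d(I)>3ld$. Such an $I'$ has $\eta_d(I')>0$, so it is regular. Its strict ancestors contribute at most $3ld$ to $G_d$. Thus $\sum_{I\subset I'}\eta_d(I)\ind_I>3d$ on $O_{l+1}\cap I'$, and \eqref{e.pack} gives $|O_{l+1}\cap I'|\le|I'|/3$. Summing over $I'$ we get $|O_{l+1}|\le|O_l|/3$.
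\end{proof}

\section{The size lemma}\label{s.size}

We now choose the signs. Suppose that a function is evenly spread over about $r^3$ subintervals of $I$. It may still be highly concentrated inside each of them, so Bessel's inequality allows it to have exponentially many large coefficients. For the Walsh system this does happen. Random signs rule it out, for all functions at once.

\begin{lemma}[Size lemma]\label{l.size}
Let $r\ge0$, and put $\rho=r+2$, $d=d_r$ and $D=2^d$. The signs of rank $r$ can be chosen so that the following holds. Let $I\in\D_k$ with $k\le r-d$, and let $g$ satisfy $\avg{|g|}_J\le2$ for all $J\in\D_{k+d}$ contained in $I$. Then
\[
\#\{m:\ |\avg{gw_{I,m}}_I|>1/\rho\}<D^2 .
\]
\end{lemma}

\begin{proof}
Choose the signs independently and uniformly at random. Suppose that the conclusion fails for some $I$ and $g$. Then there is a set $A$ of $D$ indices $m$, with distinct values of $\lfloor m/D\rfloor$, such that $|\avg{gw_{I,m}}_I|>1/\rho$ for $m\in A$. Let $\epsilon_m$ be the sign of $\avg{gw_{I,m}}_I$, and put $W=\sum_{m\in A}\epsilon_mw_{I,m}$. Let $J$ run over the $D$ members of $\D_{k+d}$ contained in $I$. Then
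\[
\frac D\rho<\avg{gW}_I=\frac1D\sum_J\avg{gW}_J\le\frac2D\sum_J\max_J|W| .
\]
The function $W$ is constant on the members of $\D_{r+1}$. So there are points $y_J\in J\cap2^{-r-1}\mathbb Z$ and signs $\theta_J$ such that
\begin{equation}\label{e.event}
\sum_J\sum_{m\in A}\theta_J\,\epsilon_m\,w_{I,m}(y_J)>\frac{D^2}{2\rho}.
\end{equation}

This inequality no longer involves $g$. Fix $I$, the pairs $(m,\epsilon_m)$ and the pairs $(y_J,\theta_J)$, and condition on all signs of generations other than $k+d$. By Lemma \ref{l.basic}(iii), the term with index $(J,m)$ is a fixed sign times $\sigma(J,\lfloor m/D\rfloor)$. The $D^2$ tiles that appear in this way are distinct. Hence the left side of \eqref{e.event} is a sum of $D^2$ independent symmetric signs. By Hoeffding's inequality and $D\ge64\rho^3$, the probability of \eqref{e.event} is at most
\[
\exp\big(-D^2/(8\rho^2)\big)\le e^{-8\rho D}.
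\]
There are at most $2^\rho$ choices for $I$, for each pair $(m,\epsilon_m)$, and for each pair $(y_J,\theta_J)$. The total number of choices is at most $2^{\rho(2D+1)}\le e^{3\rho D}$. Thus the conclusion fails with probability at most $e^{-5\rho D}<1$.
\end{proof}

\section{Proof of Proposition \ref{p.main}}\label{s.proof}

For each rank take the signs given by Lemma \ref{l.size}. If $\|f\|_1>1$ we may take $F=[0,1)$ and $G_d=0$. So assume that $\|f\|_1\le1$, and let $\Omega$ and $G_d$ be as in Section \ref{s.tree}. By Lemma \ref{l.G} it remains to prove \eqref{e.main}.

Fix $r$ and let $\rho$, $d$ and $D$ be as in Lemma \ref{l.size}. For a regular $I\in\D_k$ with $k\le r-d$, put $f_I=f\ind_{I\setminus\Omega_d(I)}$. Consider a member of $\D_{k+d}$ contained in $I$. It is regular, or it belongs to $\mathcal J$, or it lies in $\Omega_d(I)$. In each case the average of $|f_I|$ over it is at most $2$. So Lemma \ref{l.size} applies to $f_I$.

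For such $I$, call the tile $(I,l)$ \emph{large} if $|\avg{f_Iw_{I,l}}_I|>1/\rho$. Each $I$ carries fewer than $D^2$ large tiles. If it carries one, then $\avg{|f|}_I>1/\rho$, and the intervals of one generation with this property have total length at most $\rho\|f\|_1$. Since $D<128\rho^3$,
\[
\sum_{(I,l)\text{ large}}|I|\le D^2\rho^2\|f\|_1\lesssim\rho^8\|f\|_1 .
\]
Let $F_r$ be the union of the sets
\[
\{x\in I\setminus\Omega:\ |T_{(I,l+1)}f(x)|>C_0d\}
\]
over all large tiles $(I,l)$ with $l$ even. If the absolute constant $C_0$ is large enough, Lemma \ref{l.tree} gives $|F_r|\lesssim\rho^{-2}\|f\|_1$. Therefore $F=\Omega\cup\bigcup_rF_r$ has measure $\lesssim\|f\|_1$.

Now let $x\notin F$ and $n=2^r+m$ with $0\le m<2^r$. Since $|E_rf(x)|\le1$, by \eqref{e.partial} and \eqref{e.tree} it suffices to estimate
\[
\sum_{k\in\K}\Pi_{I_k(x),m_k-1}f(x),\qquad m_k=\lfloor m/2^k\rfloor .
\]
If $k\in\K$, $k\le r-d$ and the tile $(I_k(x),m_k-1)$ is not large, then
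\[
|\Pi_{I_k(x),m_k-1}f(x)|\le1/\rho+\eta_d(I_k(x)).
\]
The moduli of all such terms add up to at most $1+G_d(x)$.

Suppose first that no tile in the sum is large. The other terms have $r-d<k<r$, and each has modulus at most $1$. They contribute at most $d$.

Otherwise let $k_0$ be the least $k\in\K$ whose tile is large. The terms with $k<k_0$ have already been estimated. By \eqref{e.tree}, the terms with $k\ge k_0$ add up to $T_Pf(x)$, where $P=(I_{k_0}(x),m_{k_0})$. Since $x\notin\Omega\cup F_r$, we have $|T_Pf(x)|\le C_0d$.

In both cases \eqref{e.main} follows, and the proposition is proved.

\section{Lower bounds}\label{s.lower}

\subsection{Two lemmas}
The first lemma is a standard category argument, which goes back to Saks, \cite{Sa}. Given a bounded orthonormal system and a positive sequence $\gamma$, put $S_\gamma f=\sup_n|S_nf|/\gamma(n)$.

\begin{lemma}\label{l.baire}
Let $0<\kappa\le1$. Suppose that for every $t$ there is $g$ with $\|g\|_1\le1$ and $|\{S_\gamma g>t\}|\ge\kappa$. Then there is $f\in L^1$ such that $\limsup_n|S_nf|/\gamma(n)=\infty$ on a set of measure at least $\kappa$.
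\end{lemma}

\begin{proof}
Each $S_n$ is continuous from $L^1$ to $L^\infty$. Hence the sets
\[
U_k=\{f\in L^1:\ |\{S_\gamma f>k\}|>\kappa-1/k\}
\]
are open. To see that they are dense, fix $f$. By scaling, choose $g$ of arbitrarily small norm such that $S_\gamma g>2k$ on a set of measure at least $\kappa$. At each point of this set, at most one of the functions $f+ig$, $0\le i\le k$, satisfies $S_\gamma(f+ig)\le k$. Hence one of these functions belongs to $U_k$. By Baire's theorem there is $f\in\bigcap_kU_k$, and then $|\{S_\gamma f=\infty\}|\ge\kappa$.
\end{proof}

The second lemma says that among exponentially many orthogonal kernels, some kernel has the right signs at a random set of points. The proof uses an adapted Riesz product.

\begin{lemma}\label{l.select}
For $1\le i\le H$ let $\mu_i$ be a probability measure, and let $K_{i1},\dots,K_{iQ}$ be pairwise orthogonal in $L^2(\mu_i)$, with
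\[
|K_{iq}|\le A_i,\qquad \int|K_{iq}|\,d\mu_i\ge\alpha_i .
\]
Let $y_i$ have law $\mu_i$ and let $\epsilon_i$ be symmetric signs, all independent. Then
\[
\E\max_q\sum_i\epsilon_iK_{iq}(y_i)\ge\frac12\sum_i\Big(\alpha_i-A_i\sqrt{2^H/Q}\Big).
\]
\end{lemma}

\begin{proof}
Put $p_0(q)=1/Q$ and $u_{iq}=\operatorname{sgn}K_{iq}(y_i)$. Define recursively
\[
\bar u_i=\sum_qp_{i-1}(q)u_{iq},\qquad p_i(q)=p_{i-1}(q)\big(1+\tfrac12\epsilon_i(u_{iq}-\bar u_i)\big).
\]
Each $p_i$ is a probability vector with entries at most $2^H/Q$. The sequence $(p_i)$ is a martingale for the filtration generated by the pairs $(y_i,\epsilon_i)$. Hence
\begin{align*}
\E\sum_qp_H(q)\epsilon_iK_{iq}(y_i)&=\E\sum_qp_i(q)\epsilon_iK_{iq}(y_i)\\
&=\frac12\,\E\Big[\sum_qp_{i-1}(q)|K_{iq}(y_i)|-\bar u_i\sum_qp_{i-1}(q)K_{iq}(y_i)\Big].
\end{align*}
The point $y_i$ is independent of $p_{i-1}$, so the first sum has expectation at least $\alpha_i$. For the second we use $|\bar u_i|\le1$ and orthogonality:
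\[
\Big\|\sum_qp_{i-1}(q)K_{iq}\Big\|_{L^2(\mu_i)}\le A_i\Big(\sum_qp_{i-1}(q)^2\Big)^{1/2}\le A_i\sqrt{2^H/Q}.
\]
Sum over $i$, and note that the maximum over $q$ is at least the average with weights $p_H$.
\end{proof}

Below we apply $S_n$ to finite sums of Dirac masses of total variation at most $1$. Almost surely these sit at Lebesgue points of all the $\phi_n$. We may then replace each mass by the normalized indicator of a short interval. This changes any finite number of partial sums by an arbitrarily small amount in $L^\infty$. So it suffices to find a measure of this kind in place of the function $g$.

\subsection{Proof of Theorem \ref{t.lower}}
We use Olevskii's inequality, \cite[Chapter I, \S1]{Ol}. If $\varphi_1,\dots,\varphi_\ell$ are orthonormal on $[0,1)$ and bounded by $B$, then for all real $a_i$,
\begin{equation}\label{e.ol}
\max_i|a_i|\cdot\max_{m\le\ell}\Big\|\sum_{i\le m}a_i\varphi_i\Big\|_1\ge c(B)\,\frac{\log\ell}\ell\sum_{i\le\ell}a_i^2 .
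\end{equation}

Let $\ell$ be the largest integer with $\ell\,4^{\ell^3}\le N$, so that $\log\ell\eqsim L_2(N)$ for large $N$. Put $H=\ell^3$. Split the first $\ell\,4^H$ indices into $4^H$ consecutive blocks of length $\ell$. Call a block \emph{active} at $x$ if the mean of $\phi_n(x)^2$ over the block is at least $1/2$. This mean has integral $1$ and is at most $B^2$. So each block is active on a set of measure at least $1/(2B^2)$. It follows that the set $X$ of points with at least $4^H/(4B^2)$ active blocks has measure at least $1/(4B^2)$.

Fix $x\in X$. By \eqref{e.ol}, each active block $q$ has an initial segment for which the kernel
\[
K_q(y)=\sum_{n\text{ in the segment}}\phi_n(x)\phi_n(y)
\]
satisfies $\|K_q\|_1\ge\alpha$, where $\alpha=c(B)\log\ell/(2B)$. These kernels are pairwise orthogonal and bounded by $B^2\ell$.

Let $y_1,\dots,y_H$ be uniform in $[0,1)$ and let $\epsilon_1,\dots,\epsilon_H$ be symmetric signs, all independent. Put
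\[
\nu=\frac1H\sum_i\epsilon_i\delta_{y_i},\qquad Y=\max_q\int K_q\,d\nu\le2S_N^*\nu(x).
\]
Lemma \ref{l.select} gives $\E Y\ge\frac12(\alpha-2B^3\ell\,2^{-H/2})$. Changing one pair $(y_i,\epsilon_i)$ changes $Y$ by at most $2B^2\ell/H$. By the Efron--Stein inequality, the variance of $Y$ is at most $2B^4/\ell$. Hence, for large $\ell$, we have $Y\ge\alpha/4$ with probability at least $1/2$.

The law of $\nu$ does not depend on $x$. By Fubini's theorem, with positive probability $S_N^*\nu\ge\alpha/8$ on a set of measure at least $1/(8B^2)$. This proves the first assertion. If $\gamma=o(L_2)$, then $\max_{n\le N}\gamma(n)=o(L_2(N))$, and Lemma \ref{l.baire} gives the second. \qed

\subsection{The lower bound in Theorem \ref{t.main}}
The following proposition completes the proof of Theorem \ref{t.main}(ii). To gain the factor $L_4$ we let the spacing of the Dirac masses vary from place to place.

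\begin{proposition}\label{p.sharp}
For every twisted Walsh system and every positive $\gamma=o(\Lambda)$, there is $f\in L^1$ such that $\limsup_n|S_nf|/\gamma(n)=\infty$ on a set of measure at least $1/32$.
\end{proposition}

\begin{proof}
Let $h$ be a large integer, and put $u=\lfloor\log_2h\rfloor$ and $s=u2^{2h+1}$.

We read the binary digits of a point of $[0,1)$ in \emph{phases} $j=2h,2h-1,\dots,h+1$, in this order. Phase $j$ consists of \emph{rounds}, and each round reads the next $2^j$ digits. The phase ends after the first round whose last digit is $0$, or after $u$ rounds, whichever comes first. We stop when the last phase ends. The strings read in this way define a finite partition $\mathcal S$ of $[0,1)$ into dyadic intervals of generation at most $s$. Put
\[
\nu=\sum_{J\in\mathcal S}\epsilon_J|J|\,\delta_{y_J},
\]
where $y_J$ is uniform in $J$, the $\epsilon_J$ are symmetric signs, and all are independent.

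With respect to Lebesgue measure, the numbers of rounds in the $h$ phases are independent. Each equals $u$ with probability $2^{1-u}\ge2/h$. So the set $X$ of points for which some phase has $u$ rounds has measure at least $1/2$.

Fix $x\in X$ and such a phase $j$, and write $I_k=I_k(x)$. Let $\K$ be the set of even $k$ such that digit number $k+1$ of $x$ is read in phase $j$. Then $\#\K=u2^{j-1}$ and $\K\subset[0,s)$.

Let $k\in\K$ and $A_k=I_k\setminus I_{k+1}$. The points of $A_k$ share their first $k$ digits with $x$, so they too read digit $k+1$ in phase $j$. For a uniform point of $A_k$, the expected number of digits read after that one is at most
\[
2^j+2\cdot2^j+2\sum_{i<j}2^i\le5\cdot2^j .
\]
The three terms account for the current round, the rest of the phase, and the later phases. By Markov's inequality, at least half of $A_k$ is covered by members of $\mathcal S$ contained in $A_k$ of generation at most $k+1+10\cdot2^j$. Let $\mathcal S_x$ be the collection of these intervals, for all $k\in\K$. For large $h$,
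\[
H:=\#\mathcal S_x\le u2^{j-1}\,2^{10\cdot2^j}\le2^{11\cdot2^j}.
\]

Take the rank $r=2^{12\cdot2^j}$. For large $h$ we have $r\ge s+H+2$. For $0\le q<Q=2^{r-s}$ define $n(q)$ and $n'(q)$ by \eqref{e.nq}. By \eqref{e.diff},
\[
S_{n(q)}\nu(x)-S_{n'(q)}\nu(x)=\int K_q\,d\nu,\qquad K_q(y)=\phi_{n(q)}(x)\phi_{n(q)}(y)\kappa(y),
\]
where $\kappa=\sum_{k\in\K}(2^{k+1}\ind_{I_{k+1}}-2^k\ind_{I_k})$. On $A_k$, with $k\in\K$, the function $\kappa$ is constant and
\[
|\kappa|=2^k-\sum_{k'\in\K,\ k'<k}2^{k'}\ge2^{k-1}.
\]
Hence on each $J\in\mathcal S_x$ the functions $|J|K_q$ have a constant modulus $\alpha_J$, independent of $q$, and
\[
\Sigma:=\sum_{J\in\mathcal S_x}\alpha_J\ge\sum_{k\in\K}\tfrac12|A_k|\,2^{k-1}=u2^{j-4}.
\]
Each $J$ has generation at most $s$. By Lemma \ref{l.basic}(iii), the restrictions of the $\phi_{n(q)}$ to $J$ are, up to sign, distinct wave packets on $J$. So the $K_q$ are pairwise orthogonal on $J$.

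Since $Q\ge2^{H+2}$, Lemma \ref{l.select} shows that
\[
Y=\max_q\sum_{J\in\mathcal S_x}\epsilon_J|J|K_q(y_J)
\]
satisfies $\E Y\ge\Sigma/4$. Also $Y\le\Sigma$, so $Y\ge\Sigma/8$ with probability at least $1/8$. Condition on the variables with $J\in\mathcal S_x$ and fix a maximizing $q$. The contribution of the other $J\in\mathcal S$ to $\int K_q\,d\nu$ is symmetric, so it is nonnegative with probability at least $1/2$. Thus, with probability at least $1/16$,
\[
\max_{2^r\le n<2^{r+1}}|S_n\nu(x)|\ge\Sigma/16\gtrsim u2^j .
\]
For these $n$ we have $\Lambda(n)\eqsim2^j\log j\eqsim u2^j$.

The indices $n$ used here lie in a finite range that depends only on $h$, and all of them exceed $h$. By Fubini's theorem we obtain $g$ with $\|g\|_1\le1$ such that $\sup_{n>h}|S_ng|/\Lambda(n)\gtrsim1$ on a set of measure at least $1/32$. Since $\gamma=o(\Lambda)$ and $h$ is arbitrarily large, Lemma \ref{l.baire} applies.
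\end{proof}

\section{Intermediate rates}\label{s.all}

\begin{proof}[Proof of Theorem \ref{t.all}]
For $r\ge2$ choose integers $s_r$ with $1\le s_r\le r/2$ and $s_r\eqsim\psi(2^r)$. We start from the system of Proposition \ref{p.main}, and in rank $r$ we change only signs of generation $s_r$. Denote the new functions and partial sums by $\phi_n'$ and $S_n'$.

By Lemma \ref{l.basic}(iii), the wave packets of generations $k\ge s_r$ do not change. So at most $s_r$ terms in \eqref{e.tree} change, and each has modulus at most $Mf$ both before and after. Hence
\[
|S_n'f|\le|S_nf|+2s_rMf,\qquad 2^r\le n<2^{r+1}.
\]
Since $\Lambda\lesssim\psi$, estimate \eqref{e.weak} shows that $f\mapsto\sup_n|S_n'f|/\psi(n)$ has weak type $(1,1)$. As in Section \ref{s.red}, it follows that $S_n'f=o(\psi(n))$ almost everywhere. This holds however the new signs are chosen.

We now choose them. Fix $r\ge2$ and write $s=s_r$. In each $J\in\D_s$ pick an interval $J'\in\D_{r+1}$, and put
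\[
g=2^{r+1-s}\sum_{J\in\D_s}\ind_{J'} .
\]
Then $\|g\|_1=1$, and $\avg{gw_{J,q}}_J=\pm1$ for every tile $(J,q)$ of generation $s$.

Enumerate $\D_s$ as $J_q$, $0\le q<2^s$, and note that $2^s\le2^{r-s}$. Let $\K$ be the set of even $k<s$, and define $n(q)$ and $n'(q)$ by \eqref{e.nq}. Fix $q$, and for $k\le s$ let $I_k$ be the member of $\D_k$ that contains $J_q$. By Lemma \ref{l.basic}(iii), the value of $E_s(\phi'_{n(q)}g)$ on $J$ is a fixed sign times $\sigma(J,q)$. So we can choose the signs $\sigma(J,q)$, $J\in\D_s$, in such a way that
\[
E_s(\phi'_{n(q)}g)=\sum_{k<s}(-1)^k\ind_{I_k\setminus I_{k+1}}+(-1)^s\ind_{I_s}.
\]
Different values of $q$ use different signs, so these choices are compatible.

Put $Z_k=\avg{\phi'_{n(q)}g}_{I_k}$. Then $|Z_k|\le1$, $Z_s=(-1)^s$, and $Z_k=\frac12((-1)^k+Z_{k+1})$ for $k<s$. Hence $Z_k\le0$ for all odd $k\le s$. For $k\in\K$ this gives
\[
Z_{k+1}-Z_k=\tfrac12(Z_{k+1}-1)\le-\tfrac12 .
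\]
By \eqref{e.diff} we get $|S'_{n(q)}g-S'_{n'(q)}g|\ge s/4$ on $J_q$. Therefore
\[
\max_{2^r\le n<2^{r+1}}|S_n'g|\ge s_r/8\quad\text{everywhere on }[0,1).
\]
If $\gamma=o(\psi)$, then $\max_{2^r\le n<2^{r+1}}\gamma(n)=o(s_r)$. Lemma \ref{l.baire} with $\kappa=1$ now gives $f\in L^1$ such that $\limsup_n|S_n'f|/\gamma(n)=\infty$ almost everywhere.
\end{proof}

\end{document}
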